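\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\vep}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\dist}{\operatorname{dist}}

\title{A Prime Orbit Theorem for Three-Dimensional Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the asymptotic formula of Margulis for three-dimensional flows, with no hyperbolicity assumption and with singularities allowed. On every closed three-manifold there is a $C^\infty$ dense set of vector fields for which, whenever the topological entropy $h$ is positive, the number of all periodic orbits of period at most $t$ is asymptotic to $e^{ht}/(ht)$, and these orbits equidistribute to the unique measure of maximal entropy. For every $C^\infty$ flow with $h>0$, the periodic orbits that are not exponentially close to degenerate satisfy two-sided bounds of order $e^{ht}/t$, and an exact asymptotic formula if the ergodic measures of maximal entropy are mixing.
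\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A mixing Anosov flow with topological entropy $h$ has asymptotically $e^{ht}/(ht)$ periodic orbits of period at most $t$. This is the prime orbit theorem of Margulis \cite{Mar}. Parry and Pollicott \cite{PP} extended it to Axiom A flows, where Bowen \cite{Bo} had shown that periodic orbits equidistribute to the measure of maximal entropy (MME). The proofs rest on uniform hyperbolicity, which is lost when recurrent orbits accumulate on a singularity or when a homoclinic tangency appears.

Pacifico, Yang, Yang and Zheng \cite{PYYZ} recently addressed the first obstacle. They proved that multi-singular hyperbolic sets, in the sense of \cite{BdL}, are Komuro expansive. They deduced bounds $C^{\pm1}e^{ht}/t$ and equidistribution for an open and dense set of star flows with positive entropy. The star property excludes tangencies. Without it, periodic orbits can be weakly hyperbolic and can follow each other arbitrarily closely.

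The purpose of this paper is to remove both obstacles in dimension three, and to obtain the exact asymptotics.

\subsection{Background}

Katok \cite{Kat} showed that entropy forces exponentially many periodic orbits on surfaces. Lima and Sarig \cite{LS} obtained the lower bound $ce^{ht}/t$ for smooth nonsingular three-dimensional flows. Buzzi, Crovisier, Lima, Luo and Yang \cite{BCLLY}, and independently Li and Liu \cite{LL}, extended it to flows with singularities, and proved that there are finitely many ergodic MMEs. For $C^\infty$ surface diffeomorphisms, Burguet \cite{Bu2} found the growth rate of the saddles whose exponents stay away from zero, and Liao and Tong \cite{LT1,LT2} recently proved prime orbit theorems for hyperbolic periodic points.

Counting \emph{all} periodic orbits is a different problem. Kaloshin \cite{Ka} showed that superexponential growth is locally generic for surface diffeomorphisms. For vector fields, even the density of exponential upper bounds, asked for by Artin and Mazur \cite{AM}, is listed as open in \cite{MRW}.

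\subsection{Statement of main results}

Throughout, $M$ is a closed three-manifold and $X$ is a $C^\infty$ vector field on $M$, with flow $(f_t)$ and topological entropy $h$. Nothing is assumed about its singularities. For a periodic orbit $\gamma$, let $\ell(\gamma)$ be its prime period, $\mu_\gamma$ its invariant probability measure, and $A_\gamma$ the derivative of its Poincar\'e map. The \emph{margin} of $\gamma$ is
\[
\mathfrak m(\gamma)=\min\Big\{|\det(I-A_\gamma)|,\ \max_\gamma|X|\Big\},
\]
and $\gamma$ is \emph{exceptional} if $\mathfrak m(\gamma)<e^{-\ell(\gamma)}$. In a statement about every flow some orbits must be discarded, since periodic orbits may come in continua. For a family $\cP$ of periodic orbits, $\cP(t)$ and $\cP(t,\Delta)$ denote those with period in $(0,t]$ and in $(t-\Delta,t]$.

\begin{main}\label{m.all}
Suppose $h>0$. Let $\mu_1,\dots,\mu_m$ be the ergodic MMEs of $X$, and let $\cP$ be the family of non-exceptional periodic orbits.
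\begin{enumerate}
\item There are $\Delta,C>0$ such that, for all large $t$,
\[
C^{-1}\frac{e^{ht}}t\le\#\cP(t,\Delta)\le\#\cP(t)\le C\frac{e^{ht}}t .
\]
\item If every $\mu_i$ is mixing, then for every $\Delta>0$,
\[
\#\cP(t)\sim m\,\frac{e^{ht}}{ht},\qquad
\#\cP(t,\Delta)\sim m\,(1-e^{-h\Delta})\frac{e^{ht}}{ht},
\]
and the averages of $\mu_\gamma$ over $\cP(t)$ and over $\cP(t,\Delta)$ converge to $\frac1m\sum_i\mu_i$.
\end{enumerate}
If $X$ is Komuro expansive on the closure of its periodic orbits, the same holds for the family of all periodic orbits.
\end{main}

The only consequence of Komuro expansivity that we use is this: two orbits that stay sufficiently close for all time, after reparametrization by an increasing homeomorphism of $\RR$, coincide.

\subsection{Application to typical vector fields}

Typically nothing has to be discarded, and mixing is automatic. Let $\Pi$ be the family of all periodic orbits.

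\begin{main}\label{m.dense}
On every closed three-manifold there is a $C^\infty$ dense set of vector fields whose periodic orbits are all hyperbolic and which satisfy the following alternative. Either $h=0$ and $\#\Pi(t)\le e^{o(t)}$, or $h>0$, there is a unique MME $\mu$, and
\[
\#\Pi(t)\sim\frac{e^{ht}}{ht},\qquad
\frac1{\#\Pi(t)}\sum_{\gamma\in\Pi(t)}\mu_\gamma\xrightarrow[t\to\infty]{w^*}\mu .
\]
\end{main}

By \cite{GY}, every three-dimensional vector field is a $C^1$ limit of Morse--Smale fields or of fields with a horseshoe. It is therefore a $C^1$ limit of Morse--Smale fields or of fields that obey the formula of Margulis.

In view of \cite{Ka}, one cannot expect the set in Theorem \ref{m.dense} to be residual. There is, however, a version with probability one. Realize $M$ as an analytic submanifold of $(-1,1)^n$. Let $(Y_j)$ be the orthogonal projections to $TM$ of the fields $\cos\langle k,x\rangle\,\partial_i$ and $\sin\langle k,x\rangle\,\partial_i$, for $k\in\mathbb Z^n$ and $1\le i\le n$, and write $|j|=|k|$. For an analytic field $X$ and $\vep_0>0$ put
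\[
X_\omega=X+\vep_0\sum_je^{-|j|}\omega_jY_j,
\]
where the $\omega_j$ are independent and uniformly distributed in $[-1,1]$.

\begin{main}\label{m.ae}
For every analytic $X$, every $\vep_0>0$ and almost every $\omega$, if $X_\omega$ has positive entropy, then its ergodic MMEs are mixing and the conclusions of Theorem \ref{m.all} hold for the family $\Pi$ of all its periodic orbits.
\end{main}

We obtain no error term, and the method does not extend to higher dimension.

The proof has three steps. Section \ref{s.local} replaces expansivity by a subexponential bound for the number of periodic orbits through a Bowen ball, a notion due to Burguet \cite{Bu2}. Section \ref{s.gap} shows that all but an exponentially small proportion of the periodic orbits spend most of their time in one Pesin block. The principle that tangencies cost entropy comes from Buzzi, Crovisier and Sarig \cite{BCS1,BCS2}. We prove a finite-time form of it and combine it with an argument modelled on Ma\~n\'e's for quasi-Anosov systems \cite{Man}. Section \ref{s.count} computes the asymptotics by inserting periodic orbits into much longer ones. This adapts the use of mixing in \cite{Mar}, the weights of Patterson \cite{Pa} and the pattern insertion of Kesten \cite{Ke}. Theorems \ref{m.dense} and \ref{m.ae} are deduced in Section \ref{s.typ}.

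\section{Preliminaries}

We view $M$ inside $\RR^n$, with the induced metric and the Euclidean distance $d$, and extend $X$ to a compactly supported field on $\RR^n$. The letters $C,c$ denote positive constants that may change from line to line. For an interval $I$ let $d_I(x,y)=\sup_{t\in I}d(f_tx,f_ty)$. Write $d_T=d_{[0,T]}$, and $B_T(x,\vep)$ for the closed $d_T$-ball. Let $\cov(Z,I,\vep)$ be the least number of sets of $d_I$-diameter at most $\vep$ that cover $Z$. It is submultiplicative under concatenation of intervals, and for all $\vep,\eta>0$,
\begin{equation}\label{e.top}
\cov(M,I,\vep)\le C_{\vep,\eta}\,e^{(h+\eta)|I|}.
\end{equation}
The Kantorovich distance between probability measures is denoted by $\dist$.

A \emph{loop} is a periodic orbit traversed $k\ge1$ times; it is \emph{primitive} if $k=1$. Its length $\ell$ is $k$ times the prime period, and its matrix $A_\gamma$ is the $k$-th power of that of the orbit. Margins and exceptional loops are defined by the same formulas as before. Since $X$ is Lipschitz, periods are bounded away from zero.

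\subsection{The scaled Poincar\'e flow}

For a regular point $x$ let $N(x)=X(x)^\perp\subset T_xM$. Let $\psi_t$ be the orthogonal projection of $Df_t$ to the normal bundle, and put $\psi^*_t=\frac{|X(x)|}{|X(f_tx)|}\psi_t$ on $N(x)$. Fix $K\ge\max\{1,h\}$ with $\|Df_t\|,\|\psi_t^*\|\le e^{K|t|}$.

For $v\in N(x)$ write $Df_tv=\psi_tv+a(t)X(f_tx)$. Differentiating gives $|a'(t)|\le C|\psi^*_tv|/|X(x)|$, so
\begin{equation}\label{e.shear}
|Df_tv|\le\frac{C(1+|t|)}{|X(x)|}\max_{u\text{ between }0\text{ and }t}|\psi_u^*v| .
\end{equation}
On the flow direction, $Df_t$ has norm at most $C/|X(x)|$.

For $t\in[0,2]$, let $P^*_{t,x}$ be the holonomy of the flow between the normal discs at $x$ and $f_tx$, read in the charts $v\mapsto\exp_y(|X(y)|v)$. These are Liao's scaled sectional Poincar\'e maps; see \cite{GY}. They are defined on a ball of uniform radius and are uniformly bounded in $C^2$. Moreover $DP^*_{t,x}(0)=\psi_t^*$, and the flight time of $v$ is $t+O(|v|)$. Indeed, in these charts the vector field has speed close to $1$ and uniformly bounded derivatives.

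\subsection{Measures of maximal entropy}

The entropy function is upper semicontinuous \cite{Ne}, so MMEs exist. If $h>0$, an ergodic MME gives no mass to the singularities, and by Ruelle's inequality $\psi^*$ has one exponent $\ge h$ and one exponent $\le-h$. Two ergodic hyperbolic measures are \emph{homoclinically related} if, on sets of positive measure, the weak unstable manifolds of each meet the weak stable manifolds of the other transversely.

\begin{theorem}[{\cite[Theorems 1.5, 1.7 and Corollary 1.6]{BCLLY}; see also \cite{LL}}]\label{t.mme}
Suppose $h>0$.
\begin{enumerate}
\item There are finitely many ergodic MMEs.
\item No hyperbolic periodic orbit is homoclinically related to two of them.
\item If no two distinct periodic orbits have commensurable periods, then all of them are mixing.
\end{enumerate}
\end{theorem}

Item (3) is read off from the proof of the cited corollary, which uses \cite{LLS}. An ergodic MME lifts to an irreducible topological Markov flow, and is Bernoulli unless the roof function is arithmetic. In that case the infinitely many closed orbits of the Markov flow have commensurable periods, and the coding is finite-to-one on them. Theorem \ref{t.mme} is the only result from a preprint on which our proofs depend.

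\subsection{Reparametrizations}

Put $\|g\|_r=\max_{1\le j\le r}\sup\|D^jg\|$.

\begin{lemma}[Yomdin \cite{Yo2}, Gromov \cite{Gr}; see \cite{Bu1}]\label{l.YG}
Let $g:[0,1]^k\to\RR^l$ be $C^r$, with $\|D^rg\|\le A$ and $A\ge1$. Then $\{|g|\le1\}$ is covered by the images of at most $C(r,k,l)A^{k/r}$ maps $\phi:[0,1]^k\to[0,1]^k$ with $\|\phi\|_{r+1}\le1$, $\|g\circ\phi\|_r\le1$ and $|g\circ\phi|\le3$.
\end{lemma}

This form is obtained as usual. One cuts the cube into cubes of side comparable to $A^{-1/r}$, replaces $g$ on each by a Taylor polynomial $Q$, and applies the algebraic lemma, at order $r+1$, to the graph of $Q$ over $\{|Q|\le2\}$.

A \emph{$T$-chart} of order $r$ is a map $\sigma:[0,1]^3\to M$ with $\|f_t\circ\sigma\|_r\le1$ for $0\le t\le T$. Case (a) below is classical.

\begin{lemma}\label{l.Y}
For every $\eta>0$ and all large $r$ there are $\vep,C>0$ with the following property. Let $\sigma$ be a $0$-chart, let $T\ge0$, and let $Z$ be one of the sets
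\[
\text{\rm(a) }\ \sigma^{-1}(B_T(x,\vep)),\qquad
\text{\rm(b) }\ \{y:\|D(f_t\circ\sigma)(y)\|\le1\text{ for }0\le t\le T\}.
\]
Then $Z$ is covered by the images of at most $Ce^{\eta T}$ maps $\phi$ such that $\|\phi\|_1\le1$ and $\sigma\circ\phi$ is a $T$-chart.
\end{lemma}

\begin{proof}
Let $F=f_p$ with $p$ large. By the chain rule we can choose $\vep$ so small that $\|g\|_r\le\vep$ implies $\|F\circ g\|_r\le2e^{Kp}\vep$. By induction on $j\le T/p$, we cover $Z$ by maps $\phi$ with $\|\phi\|_1\le\vep$ and $\|F^i\sigma\phi\|_r\le\vep$ for all $i\le j$. For $j=0$ it suffices to subdivide the cube.

Given $\phi$ at step $j$, put $g=F^{j+1}\sigma\phi$. In case (a), apply Lemma \ref{l.YG} to $(g-F^{j+1}x)/\vep$. In case (b), apply it to $Dg/\vep$, with $r-1$ in place of $r$. In either case the function has norm at most $1$ on $\phi^{-1}(Z)$. We obtain at most $C_re^{3Kp/(r-1)}$ maps $\phi'$ with $\|\phi'\|_r\le1$ and $\|g\phi'\|_r\le C_r\vep$. In case (b) the last bound follows from $D(g\phi')=(Dg\circ\phi')D\phi'$. Also $\|F^i\sigma\phi\phi'\|_r\le C_r\vep$ for $i\le j$. A subdivision into a number of cubes that depends only on $r$ removes the factor $C_r$ and completes the step.

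A final bounded subdivision takes care of the intermediate times. The resulting growth rate is at most $3K/(r-1)+p^{-1}\log C_r$, which is less than $\eta$ if first $r$ and then $p$ are large.
\end{proof}

By (a) and \eqref{e.top}, for every $\eta>0$ and large $r$ the manifold is covered by $Ce^{(h+\eta)T}$ $T$-charts. The same statements hold for $-X$.

\section{Local growth of periodic orbits}\label{s.local}

\begin{definition}
A family $\cL$ of loops is \emph{tame} if for every $\eta>0$ there are $\vep,C>0$ such that, for every $x$ and every integer $T\ge1$, at most $Ce^{\eta T}$ loops of $\cL$ with length in $(T-1,T]$ meet $B_T(x,\vep)$.
\end{definition}

By \eqref{e.top}, a tame family satisfies
\begin{equation}\label{e.upper}
\#\{\gamma\in\cL:\ell(\gamma)\le T\}\le e^{(h+o(1))T}.
\end{equation}

\begin{lemma}\label{l.isol}
There is $C_0$ with the following property. Let $\gamma$ be a loop of length $\ell\le T$ with $\mathfrak m(\gamma)\ge e^{-L}$, where $L\ge T\ge1$. Let $Z\subset M\times\RR$ be a connected set that meets $\gamma\times\{\ell\}$ and on which $d(f_tx,x)\le e^{-C_0L}$. Then every $(x,t)\in Z$ with $f_tx=x$ lies in $\gamma\times\{\ell\}$.
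\end{lemma}

\begin{proof}
For $p\in\gamma$ consider the map $(v,u)\mapsto\exp_p^{-1}f_{\ell+u}(\exp_pv)-v$ on the ball of radius $e^{-CT}$ in $N(p)\times\RR$. Its $C^2$ norm is at most $e^{CT}$. Its Jacobian at $0$ has modulus $|X(p)||\det(I-A_\gamma)|\ge e^{-KT-2L}$.

Now let $(x,t)$ be at Riemannian distance $\varrho$ from $\gamma\times\{\ell\}$, and take for $p$ a point of $\gamma$ nearest to $x$. For a suitable $C_1$, Taylor's formula gives $d(f_tx,x)\ge e^{-C_1L}\varrho$ whenever $\varrho\le e^{-C_1L}$. If $C_0>2C_1$, then $\varrho$ never equals $e^{-C_1L}$ on $Z$. By connectedness it is smaller everywhere on $Z$, and the lemma follows.
\end{proof}

\begin{proposition}\label{p.tame}
The non-exceptional loops form a tame family. If $X$ is Komuro expansive on the closure of its periodic orbits, the family of all loops is tame.
\end{proposition}

\begin{proof}
Cover $B_T(x,\vep)$ by $Ce^{\eta T}$ $T$-charts of order $r$. For each such chart $\sigma$, the function
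\[
g(y,t)=3e^{C_0T}\big(f_t\sigma(y)-\sigma(y)\big),\qquad(y,t)\in[0,1]^3\times[T-1,T],
\]
satisfies $\|D^rg\|\le C_re^{C_0T}$. By Lemma \ref{l.YG}, its zeros are covered by $C_re^{4C_0T/r}$ connected sets on which $|g|\le3$. By Lemma \ref{l.isol} with $L=T$, each of these accounts for at most one non-exceptional loop. Since $r$ can be arbitrarily large, the first claim follows.

The second claim is the argument of \cite[Section 6.2]{PYYZ}. Two loops through $B_T(x,\vep)$ whose lengths are at most $T$ and differ by at most $\vep$ stay $C\vep$-close after a linear reparametrization. For small $\vep$ they lie on the same orbit, and hence coincide.
\end{proof}

Theorem \ref{m.all} is therefore a consequence of the following statement.

\begin{theorem}\label{t.main}
Suppose $h>0$, and let $\cL$ be a tame family that contains all non-exceptional loops. Then conclusions (1) and (2) of Theorem \ref{m.all} hold for the family $\cP$ of primitive loops in $\cL$.
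\end{theorem}

We fix such $X$ and $\cL$ until the end of Section \ref{s.count}. A subfamily is \emph{negligible} if, for some $h'<h$, it has $O(e^{h'T})$ loops of length at most $T$. A property holds for \emph{typical} loops if the exceptions form a negligible family. Tameness gives the following criterion.

\begin{itemize}
\item[$(*)$] For every $h'<h$ there is $\vep>0$ such that a subfamily is negligible whenever, for each $T$, its loops with length in $(T-1,T]$ all meet a set $Z_T$ with $\cov(Z_T,[0,T],\vep)=O(e^{h'T})$.
\end{itemize}

\section{Estimates near tangencies and singularities}\label{s.gap}

Put $\xi=h/10$, $\delta=h\xi/(20K)$ and $\chi=\delta/20$. For an integer $s\ge1$, let $\cN_s$ be the set of points $x$ that satisfy one of the following conditions:
\begin{itemize}
\item[(N1)] $|X(x)|<e^{-\delta s}$;
\item[(N2)] $\|\psi_t^*|_{N(x)}\|\le e^{\delta s}$ for all $t\in[0,s]$, or for all $t\in[-s,0]$;
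\item[(N3)] some unit vector $v\in N(x)$ has $|\psi_t^*v|\le e^{\delta s}$ for all $t\in[-s,s]$.
\end{itemize}

\subsection{Loss of entropy}

\begin{lemma}\label{l.gap}
There is $c_0>0$ such that, for every $\vep>0$ and every $s$,
\[
\cov\big(f_{[-1,0]}(\cN_s),[-s,s],\vep\big)\le C_\vep e^{(2h-c_0)s}.
\]
\end{lemma}

\begin{proof}
Since $\vep$ is arbitrary, it suffices to treat $\cN_s$ itself, for large $s$. Let $\eta>0$ be small. We split $\cN_s$ into three parts. On time intervals where nothing is said, we use \eqref{e.top}.

\emph{Case 1: (N1) holds.} The orbit moves by at most $e^{-\delta s/2}$ during $[0,\delta s/(2K)]$, so a bounded number of sets suffices for this interval. This gives the bound $Ce^{(h+\eta)(2-\delta/(2K))s}$.

\emph{Case 2: $\|Df_t|_{T_xM}\|\le e^{\xi s}$ for all $t\in[0,s]$, or for all $t\in[-s,0]$.} Cover $M$ by $Ce^{3\xi s}$ maps $\sigma$ with $\|\sigma\|_r\le e^{-\xi s}$. Apply Lemma \ref{l.Y}(b) to each of them, for $X$ or for $-X$. This gives the bound $Ce^{(h+3\xi+2\eta)s}$. By \eqref{e.shear}, this case includes the points that satisfy (N2) but not (N1).

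\emph{Case 3: the remaining points.} They satisfy (N3) but not (N1). By \eqref{e.shear}, the plane $H$ spanned by $v$ and $X(x)$ satisfies $\|Df_t|_H\|\le e^{3\delta s}$ for $|t|\le s$. Let $\nu\in T_xM$ be a unit normal to $H$. Since Case 2 fails and $\dim M=3$, there is $t_*\in[-s,0]$ with $|Df_{t_*}\nu|\ge e^{\xi s}/2$.

Cover $M$ by $Ce^{(h+\eta)s}$ $s$-charts for $-X$, and let $x=\sigma(y)$ for one of them. Write the image of a unit vector under $D\sigma(y)$ as $w=w_H+a\nu$, with $w_H\in H$. From $|w|\le1$ and $|Df_{t_*}w|\le1$ we get $|a|\le4e^{(3\delta-\xi)s}$. Hence
\[
\|D(f_t\circ\sigma)(y)\|\le5e^{3\delta s}\qquad\text{for }0\le t\le\xi s/K .
\]
Subdivide $\sigma$ into $Ce^{9\delta s}$ pieces, so that this bound becomes $1$, and apply Lemma \ref{l.Y}(b) to each piece. The points under consideration in the image of $\sigma$ are then covered by $Ce^{(9\delta+\eta)s}$ sets of $d_{[-s,\xi s/K]}$-diameter at most $\vep$. Altogether we get the bound
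\[
C\exp\big((2h-h\xi/K+9\delta+3\eta)s\big).
\]

For small $\eta$, the exponential rate is less than $2h$ in all three cases.
\end{proof}

Fix an integer $s_0$. For a loop of length $\ell$ through $x$, call a time $t$ \emph{bad} if $f_tx\in\cN_s$ for some integer $s\in[s_0,\ell/4]$. The bad times form an $\ell$-periodic set.

\begin{lemma}\label{l.bad}
For every $\theta>0$ there is $s_0$ such that, for typical loops, the bad times have density at most $\theta$.
\end{lemma}

\begin{proof}
Let $\vep$ be given by $(*)$ for $h'=h-c_0\theta/20$, and put $\eta=c_0\theta/100$. Consider a loop with $\ell\in(T-1,T]$ whose bad times have density greater than $\theta$. Vitali's lemma on $\RR/\ell\mathbb Z$ gives disjoint intervals $[t_i-s_i,t_i+s_i]$ with $f_{t_i}x\in\cN_{s_i}$, $s_i\ge s_0$ and $\sum s_i\ge\theta\ell/10$. Choose the base point $x$ so that they all lie in $[0,\ell]$.

The intervals $J_i=[\lfloor t_i\rfloor-s_i+1,\lfloor t_i\rfloor+s_i]$ are disjoint and have at most $T/s_0$ endpoints in all. If $s_0$ is large, there are $O(e^{\eta T})$ possible collections $(J_i)$. Fix one of them. Use Lemma \ref{l.gap} on the $J_i$, and \eqref{e.top} on the complementary intervals. The corresponding base points are covered by at most
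\[
C^{T/s_0+1}e^{(h+\eta)T-c_0\theta(T-1)/10}
\]
sets of $d_T$-diameter at most $\vep$, where $C$ does not depend on $s_0$. For large $s_0$ the total is $O(e^{h'T})$.
\end{proof}

\subsection{Pesin blocks}

Let $\Lambda_C$ be the set of points $x$ with $|X(x)|\ge1/C$ along whose orbit the normal bundle splits into $\psi^*$-invariant lines $E^s\oplus E^u$, with projections $\pi^s,\pi^u$, such that
\[
\|\psi_t^*\pi^s_{f_ux}\|,\ \|\psi_{-t}^*\pi^u_{f_ux}\|\le Ce^{\chi|u|/4-2\chi t}\qquad(u\in\RR,\ t\ge0).
\]
Define $\Lambda_C'$ in the same way, with the weaker bound $Ce^{\chi|u|/2-\chi t}$. In both cases the splitting is unique, the block is compact, and the splitting is continuous on it. Since $2\chi<h$, Oseledets' theorem shows that $\bigcup_C\Lambda_C$ has full measure for every MME. We shall use the following fact:
\begin{equation}\label{e.open}
\text{for all }C_1,C_2\text{ there is an open set }V\supset\Lambda_{C_1}\text{ with }V\cap\Lambda_{C_2}\subset\Lambda'_{2C_1}.
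\end{equation}
Indeed, on $\Lambda_{C_2}$ the inequalities defining $\Lambda'_{2C_1}$ are automatic when $|u|+t$ is large. For the remaining $(u,t)$ they hold near $\Lambda_{C_1}$ by continuity.

\begin{lemma}\label{l.block}
There is $C_*$ with the following property. For every $s_0$ there is $C$ such that every sufficiently long loop whose bad times have density at most $\theta$ satisfies $\mu_\gamma(\Lambda_C)\ge1-C_*\theta$.
\end{lemma}

\begin{proof}
For an $\ell$-periodic set $A\subset\RR$ and $0<\vartheta<1/2$, let $A^\vartheta$ be the union of $A$ and of all intervals $J$ with $|J\cap A|>\vartheta|J|$. By the maximal inequality, its density is at most $C/\vartheta$ times that of $A$. If $t\notin A^\vartheta$, then every $t+u$ lies within $2\vartheta\min\{|u|,\ell\}$ of a point outside $A$.

Let $A$ be the set of bad times and $\vartheta=\delta/(20K)$. Consider a time outside $A^\vartheta$. We may take it to be $0$, and we let $x$ be the corresponding point.

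\emph{Bounded vectors contract.} Let $v\in N(x)$ be a unit vector with bounded forward orbit. Put $g(u)=\log|\psi_u^*v|$, which is $K$-Lipschitz, and $\bar g(s)=\sup_{u\ge s}g(u)$. Let $s_1=20s_0$ and assume $\ell\ge s_1$. Given $u\ge s_1$, put $u'=\min\{u,\ell\}$ and choose $w\notin A$ with $|w-u|\le2\vartheta u'$. Condition (N3) fails at $f_wx$ for $s=\lfloor u'/4\rfloor\ge u'/5$, and $w-s\ge0$. Therefore
\[
\bar g(0)\ge g(w)+\delta u'/5\ge g(u)+2\chi u' .
\]
So $\bar g(s)\le\bar g(0)-2\chi s$ for $s_1\le s\le\ell$. In particular $\bar g(0)$ is attained on $[0,s_1]$, and $\bar g(0)\le Ks_1$. The inequality applies equally from the times $\ell,2\ell,\dots$, and we obtain
\[
|\psi_t^*v|\le C_1e^{-2\chi t}\quad(t\ge0),\qquad C_1=e^{(K+2\chi)s_1}.
\]
The symmetric statement holds for vectors with bounded backward orbit.

\emph{The loop is a saddle.} Choose $s_2\ge s_0$ with $e^{\delta s_2}\ge C_1+1$, and assume $\ell\ge4s_2$. Then $x\notin\cN_{s_2}$. An eigenvalue of $A_\gamma$ of modulus one would give a vector bounded in both directions, and hence (N3). Two eigenvalues on the same side of the unit circle would give (N2). So $\gamma$ is a saddle. Unit vectors $e^s\in E^s(x)$ and $e^u\in E^u(x)$ satisfy $|e^s-e^u|>e^{-Ks_2}$, since otherwise (N3) holds with $v=e^s$. Also $|X(x)|\ge e^{-\delta s_0}$.

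\emph{Tempering.} We have shown that the function
\[
q(y)=\sup_{t\ge0}e^{2\chi t}\max\{\|\psi^*_t\pi^s_y\|,\|\psi^*_{-t}\pi^u_y\|\}
\]
is bounded in terms of $s_0$ at all times outside $A^\vartheta$. Moreover $q(f_uy)\le e^{2K|u|}q(y)$. Take $\vartheta'=\chi/(16K)$. At every time outside $(A^\vartheta)^{\vartheta'}$ the loop is then in $\Lambda_C$, with $C$ depending only on $s_0$.
\end{proof}

\begin{proposition}\label{p.typical}
For every $\theta>0$ there is $C$ such that typical loops $\gamma\in\cL$ are primitive and satisfy
\[
\mu_\gamma(\Lambda_C)\ge1-\theta,\qquad\min_i\dist(\mu_\gamma,\mu_i)<\theta .
\]
\end{proposition}

\begin{proof}
Consider a non-primitive loop with length in $(T-1,T]$. Up to $d_T$-distance $C\vep$, its base point is determined by its multiplicity, its length up to $\vep$, and a $d_{T/2}$-ball of radius $\vep$. By \eqref{e.top} and $(*)$, these loops are negligible.

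Let $\theta'\ll\theta$. By Lemmas \ref{l.bad} and \ref{l.block}, there is $C$ such that $\mu_\gamma(\Lambda_C)\ge1-\theta'$ for typical loops. Let $\mathcal K$ be the closure of the set of those $\mu_\gamma$ that satisfy this inequality and are at distance at least $\theta$ from every $\mu_i$. We claim that $\mathcal K$ contains no MME.

Suppose that such measures $\mu_{\gamma_k}$ converge to $\nu=\sum p_i\mu_i$. Two of the weights, say $p_1$ and $p_2$, exceed $\theta'$. Along a subsequence, $\mu_{\gamma_k}|_{\Lambda_C}$ converges to a measure $\nu'\le\nu|_{\Lambda_C}$ of mass at least $1-\theta'$. So $\nu'$ is not singular with respect to $\mu_1|_{\Lambda_C}$, and $\gamma_k\cap\Lambda_C$ approaches a point in the support of $\mu_1|_{\Lambda_C}$. The stable manifold theorem for the maps $P^*_{1,x}$ shows that points of $\Lambda_C$ have local stable and unstable manifolds of uniform size, varying continuously. Hence $\gamma_k$ is homoclinically related to $\mu_1$ for large $k$. The same holds for $\mu_2$, which contradicts Theorem \ref{t.mme}(2).

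Cover $\mathcal K$ by finitely many closed balls of invariant measures that contain no MME. They are convex, and by upper semicontinuity the entropy on them is at most some $h'<h$. Take $(T,\vep)$-separated sets of points on loops with length in $(T-1,T]$ and with $\mu_\gamma$ in one of these balls. The averages of their empirical measures accumulate in that ball. By the standard entropy estimate for separated sets, their growth rate is at most $h'$, for every $\vep$. Now apply $(*)$.
\end{proof}

\section{Counting and equidistribution: proof of Theorem \ref{m.all}}\label{s.count}

Choose $\rho\in(0,1)$ such that the $\mu_i$ are more than $3\rho$ apart. Fix $\mu=\mu_i$ and put
\[
\cL_\mu=\{\gamma\in\cL:\dist(\mu_\gamma,\mu)<\rho\},\qquad
\mathsf n(I)=\sum_{\gamma\in\cL_\mu,\ \ell(\gamma)\in I}\ell(\gamma)e^{-h\ell(\gamma)} .
\]
We shall compare $\mathsf n(I)$ with the correlations of $\mu$.

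Let $\Sigma$ be a small open transverse disc, identified with a disc in $\RR^2$. An invariant measure $\nu$ induces a measure on $\Sigma$ by $\hat\nu(E)=\nu(f_{[0,\kappa]}E)/\kappa$, for any small $\kappa$. For a primitive loop, $\ell(\gamma)\hat\mu_\gamma$ counts the points of $\gamma\cap\Sigma$. Choose $\Sigma$ and $C_1$ with $\hat\mu(\Sigma\cap\Lambda_{C_1})>0$.

By Besicovitch's theorem there is $z\in\Sigma\cap\Lambda_{C_1}$ that is a $\hat\mu$-density point of $\Lambda_{C_1}$ for every norm whose unit ball is a rational parallelogram. We may also require that $\hat\mu(B(z,r))\ge r^3$ for all small $r$, since this holds almost everywhere.

Fix $0<\beta<\rho/10$. Take affine coordinates $x=(x^s,x^u)$ centered at $z$, with rational basis vectors very close to unit vectors in the stable and unstable directions of $z$ in $\Sigma$. Put
\[
U=(-r,r)^2,\quad U^+=(1+\beta)\overline U,\quad E=U\cap\Lambda_{C_1},\quad G=U\cap\Lambda'_{2C_1}.
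\]
There are arbitrarily small $r$ with $\hat\mu(U^+)\le(1+2\beta)^4\hat\mu(U)$, since otherwise $\hat\mu(U)=O(r^4)$. We take $r$ small with this property, so that
\begin{equation}\label{e.box}
\alpha:=\hat\mu(E)>0,\qquad\hat\mu(U^+)<e^{9\beta}\alpha .
\end{equation}
Below, the constants implicit in $O(\beta)$ depend only on $h$.

\subsection{Branches}

Fix $t_0$ with $e^{-t_0}\le\min\{1/4,\inf_\Sigma|X|\}$, and let
\[
\mathcal Z=\{(x,t)\in U^+\times(0,\infty):f_tx\in U^+\}.
\]
For $(x,t)\in\mathcal Z$ we write $y=f_tx$. A \emph{branch} is a connected component $b$ of $\mathcal Z$ with two properties:
\begin{itemize}
\item[(B1)] the map $(x,t)\mapsto(x^s,y^u)$ is a diffeomorphism from $b$ onto $U^+$, and the induced map $(x^s,y^u)\mapsto(y^s,x^u)$ is $\frac12$-Lipschitz for the maximum norm;
\item[(B2)] if $(x,t),(x',t')\in b$, then $t\ge t_0$, $|t-t'|\le\beta$ and $d_t(x,x')\le\beta$.
\end{itemize}
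The next lemma is a version of Katok's construction \cite{Kat}.

\begin{lemma}\label{l.branch}
If the axes are close enough to the stable and unstable directions and $r$ is small enough, then every $(x,t)$ with $x,f_tx\in G$ and $t$ large lies in a branch.
\end{lemma}

\begin{proof}
Take $0=\tau_0<\dots<\tau_q=t$ with gaps in $[1,2]$. Put $x_i=f_{\tau_i}x$ and $m_i=\min\{\tau_i,t-\tau_i\}$. Write the scaled Poincar\'e map from $x_{j-1}$ to $x_j$ as $\psi^*+R_j$, so that $R_j(0)=0$ and $\|DR_j(v)\|\le C|v|$. Let $\Gamma_{ij}=\psi^*_{\tau_i-\tau_j}\pi^s_{x_j}$ for $j\le i$, and $\Gamma_{ij}=-\psi^*_{\tau_i-\tau_j}\pi^u_{x_j}$ for $j>i$. Since both endpoints lie in $\Lambda'_{2C_1}$,
\[
\|\Gamma_{ij}\|\le2C_1e^{\chi m_j/2-\chi|\tau_i-\tau_j|}.
\]
Let $p=(p^s,p^u)\in E^s(x)\times E^u(y)$. The orbits $(v_i)$ of the scaled maps with $\pi^sv_0=p^s$ and $\pi^uv_q=p^u$ are the solutions of
\[
v_i=\psi^*_{\tau_i}p^s+\psi^*_{\tau_i-t}p^u+\sum_{j=1}^q\Gamma_{ij}R_j(v_{j-1}).
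\]
Use the norm $\|v\|=\max_ie^{\chi m_i/2}|v_i|$. The first two terms are $O(|p|)$, and the sum has derivative $O(\|v\|)$, uniformly in $t$. By the contraction principle, for $p$ in a ball of uniform radius there is a solution that is smooth in $p$ and has $\|v\|\le C|p|$. The derivative of $p\mapsto(v_0,v_q)$ differs from the inclusion by $O(e^{-\chi t}+|p|)$. Since $\sum|v_i|\le C|p|$, the corresponding orbit segment has duration $t+O(|p|)$ and stays $O(|p|)$-close to that of $x$.

Move the endpoints of these segments to $\Sigma$ along the flow, and let $p$ range over a ball whose radius is a large fixed multiple of $r$. We obtain an open subset of the surface $\{(x',t'):x',f_{t'}x'\in\Sigma\}$. By continuity of the splitting on $\Lambda'_{2C_1}$, it is a graph in the variables $(x'^s,y'^u)$ over a neighborhood of $U^+$, and on $U^+$ the function $(y'^s,x'^u)$ is $\beta/4$-Lipschitz. This function takes a value in $U$ at $(x^s,y^u)$, so it maps $U^+$ into $U^+$. The graph over $U^+$ is thus a compact, connected and relatively open subset of $\mathcal Z$. It satisfies (B1), and (B2) for small $r$.
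\end{proof}

By (B1), a branch $b$ contains exactly one pair $(x,t)$ with $f_tx=x$. This defines a loop $\gamma_b$, whose length we denote by $\ell(b)$. Likewise, for any two branches $b,b'$ there are unique $(x,t)\in b$ and $(y,t')\in b'$ with $f_tx=y$ and $f_{t'}y=x$. They form a loop $b*b'$, with
\begin{equation}\label{e.add}
|\ell(b*b')-\ell(b)-\ell(b')|\le2\beta .
\end{equation}
Since branches are connected components, \emph{the triple $(b*b',x,t)$ determines $(b,b')$.}

The derivative $A$ of the Poincar\'e map of a branch satisfies
\[
\max\{|w^u|,|(Aw)^s|\}\le\tfrac12\max\{|w^s|,|(Aw)^u|\}\qquad(w\in\mathbb C^2),
\]
and a product of two such matrices satisfies the same inequality. Hence the multipliers of $\gamma_b$ and $b*b'$ have modulus outside $(\frac12,2)$. By the choice of $t_0$ these loops are non-exceptional, so they belong to $\cL$. Let $\cB$ be the set of branches with $\gamma_b\in\cL_\mu$.

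\subsection{Returns}

For an invariant measure $\nu$, a Borel set $F\subset U^+$ and an interval $I$, put
\[
\cR_\nu(F,I)=\int_F\#\{t\in I:f_tx\in F\}\,d\hat\nu(x).
\]
Define $\cR'_\nu(F,I)$ in the same way, but count only those $t$ for which the empirical measure of $f_{[0,t]}(x)$ is at distance less than $\rho/2$ from $\mu$. For bounded $I$, the ergodic theorem gives
\begin{equation}\label{e.prime}
\cR_\mu'(F,t+I)=\cR_\mu(F,t+I)+o(1)\qquad(t\to\infty).
\end{equation}

\begin{lemma}\label{l.corr}
We have $\cR_\mu(F,I)\le C(1+|I|)$. There are $\Delta,c>0$ such that $\cR_\mu(E,[t,t+\Delta])\ge c$ for all $t>0$. If $\mu$ is mixing, then $\cR_\mu(F,t+I)\to|I|\,\hat\mu(F)^2$ as $t\to\infty$.
\end{lemma}

\begin{proof}
The first claim holds because returns to $\Sigma$ are uniformly separated in time. For small $\kappa$, the set $F_\kappa=f_{[0,\kappa]}F$ has measure $\kappa\hat\mu(F)$, and
\[
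\mu(F_\kappa\cap f_{-u}F_\kappa)=\int_F\sum_{t:\,f_tx\in F}(\kappa-|t-u|)_+\,d\hat\mu(x).
\]
So $\kappa^2\cR_\mu(F,I)$ lies between the integrals of the left side over $I$ shrunk by $\kappa$ and over $I$ enlarged by $\kappa$. The second claim now follows from the mean ergodic theorem. The third follows from mixing, on letting $\kappa\to0$.
\end{proof}

For $I=[u_1,u_2]$ put $I^+=[u_1-\beta,u_2+\beta]$ and $I^-=(u_1+\beta,u_2-\beta)$.

\begin{lemma}\label{l.visits}
Fix $I\subset[1,\infty)$ and $\theta>0$. A typical $\gamma\in\cL_\mu$ satisfies
\[
\cR_{\mu_\gamma}(U^+,I^+)\le\cR_\mu(U^+,I^+)+\theta,\qquad
\cR'_{\mu_\gamma}(G,I^-)\ge\cR'_\mu(E,I^-)-\theta,
\]
and it equals $\gamma_b$ for $e^{O(\beta)}\alpha\,\ell(\gamma)$ branches $b$. Any loop equals $\gamma_b$ for at most $C\ell(\gamma)$ branches.
\end{lemma}

\begin{proof}
By Proposition \ref{p.typical}, we may assume that $\gamma$ is long and primitive, and that $\mu_\gamma$ is as close to $\mu$ as we wish. The quantities $\hat\nu(U^+)$ and $\cR_\nu(U^+,I^+)$ are upper semicontinuous in $\nu$. This gives the first inequality and, by \eqref{e.box}, $\hat\mu_\gamma(U^+)\le e^{9\beta}\alpha$.

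Let $\theta'>0$. Since $f_{[-1,1]}\Lambda_C\subset\Lambda_{Ce^K}$, Proposition \ref{p.typical} also gives $C_2$ such that $\hat\mu_\gamma(\Sigma\setminus\Lambda_{C_2})\le\theta'$ for typical loops. Take $V$ from \eqref{e.open}. The quantities $\hat\nu(U\cap V)$ and $\cR'_\nu(U\cap V,I^-)$ are lower semicontinuous in $\nu$, and $E\subset U\cap V$. For $\nu=\mu_\gamma$, replacing $U\cap V$ by $G$ lowers them by at most $C(1+|I|)\theta'$. For small $\theta'$ we get the second inequality, and $\hat\mu_\gamma(G)\ge e^{-\beta}\alpha$.

Finally, distinct branches with $\gamma_b=\gamma$ give distinct points of $\gamma\cap U^+$. By Lemma \ref{l.branch}, every point of $\gamma\cap G$ arises in this way.
\end{proof}

\begin{lemma}\label{l.growth}
$\limsup_{t\to\infty}\frac1t\log\#\{\gamma\in\cL_\mu:\ell(\gamma)\le t\}=h$.
\end{lemma}

\begin{proof}
The upper bound is \eqref{e.upper}. By Lemma \ref{l.corr} and \eqref{e.prime}, for large $t$ the points that contribute to $\cR'_\mu(E,[t,t+\Delta])$ have $\hat\mu$-measure at least $c$. Their returns lie in branches of $\cB$. Flowing for a short time, we get a set of $\mu$-measure at least $c'>0$ that is covered by $\#\{b\in\cB:\ell(b)\le t+\Delta+1\}$ sets of $d_t$-diameter at most $2\beta$.

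The growth rate is therefore at least $\liminf_t-\frac1t\log\mu(B_t(x,2\beta))$. This function of $x$ is monotone along orbits, so it is constant almost everywhere. By the Brin--Katok theorem \cite{BK} it tends to $h$ as $\beta\to0$, and $\cL_\mu$ does not depend on $\beta$.
\end{proof}

\subsection{Inserting one periodic orbit into another}

\begin{proposition}\label{p.key}
As a compact interval $I$ of fixed length moves to $+\infty$,
\[
e^{-O(\beta)}\cR_\mu(E,I^-)-o(1)\le\alpha^2\,\mathsf n(I)\le e^{O(\beta)}\cR_\mu(U^+,I^+)+o(1).
\]
\end{proposition}

\begin{proof}
Put $B(I)=\sum_{b\in\cB,\,\ell(b)\in I}e^{-h\ell(b)}$. By Lemma \ref{l.visits}, $B(I)=e^{O(\beta)}\alpha\,\mathsf n(I)+o(1)$. In view of \eqref{e.prime}, it suffices to prove that
\begin{equation}\label{e.key}
e^{-O(\beta)}\cR'_\mu(E,I^-)\le\alpha B(I)\le e^{O(\beta)}\cR_\mu(U^+,I^+)
\end{equation}
for each fixed $I$ far enough from $0$. For $\zeta,T>0$ define
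\[
w(t)=\exp(-ht+\zeta T-\zeta|t-T|),\qquad S=\sum_{\gamma\in\cL_\mu}\ell(\gamma)\,w(\ell(\gamma)).
\]
By \eqref{e.upper}, $S$ is finite. By Lemma \ref{l.growth}, there is a sequence of pairs $(\zeta,T)$ along which $\zeta\to0$ and $S\to\infty$. All limits below are taken along this sequence. Since $w(t)\le e^{(\zeta-h)t}$, a negligible family contributes $O(1)$ to $S$. Also $w(t+u)/w(t)\to e^{-hu}$, uniformly in $t$ and in bounded $u$.

We estimate in two ways the sum
\[
\Xi=\sum_{b,b'\in\cB,\ \ell(b)\in I}w\big(\ell(b*b')\big).
\]
On the one hand, \eqref{e.add} and Lemma \ref{l.visits} give
\[
\Xi=e^{O(\beta)}B(I)\sum_{b'\in\cB}w(\ell(b'))=e^{O(\beta)}B(I)\,\alpha S+O(1).
\]
On the other hand, we can count the triples $(b*b',x,t)$. Fix $\theta>0$.

\emph{Upper bound.} At the cost of an error $O(1)$, keep only the $b'$ that are very long and satisfy $\dist(\mu_{\gamma_{b'}},\mu)<\rho/2$. Then (B2) shows that $b*b'\in\cL_\mu$. The pair $(x,t)$ satisfies $x,f_tx\in U^+$ and $t\in I^+$. Any loop $\gamma$ carries $O(\ell(\gamma))$ such pairs, and a primitive loop carries exactly $\ell(\gamma)\cR_{\mu_\gamma}(U^+,I^+)$. Since the triple determines $(b,b')$, Lemma \ref{l.visits} gives
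\[
\Xi\le\big(\cR_\mu(U^+,I^+)+\theta\big)S+O(1).
\]

\emph{Lower bound.} Let $\gamma\in\cL_\mu$ be typical, and let $(x,t)$ be one of the pairs counted by $\ell(\gamma)\cR'_{\mu_\gamma}(G,I^-)$. By Lemma \ref{l.branch}, the pairs $(x,t)$ and $(f_tx,\ell(\gamma)-t)$ lie in branches $b$ and $b'$. By (B2), both branches belong to $\cB$, and $\ell(b)\in I$. By the uniqueness in the definition of $b*b'$, the triple associated with $(b,b')$ is $(\gamma,x,t)$. Hence
\[
\Xi\ge\big(\cR'_\mu(E,I^-)-\theta\big)S-O(1).
\]
Divide by $S$, pass to the limit, and let $\theta\to0$. This proves \eqref{e.key}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t.main} and \ref{m.all}]
By Proposition \ref{p.typical}, $\cP$ differs from the disjoint union of the $\cL_{\mu_i}$ by a negligible family. The number of loops of $\cL_\mu$ with length in $J$ is $\int_Ju^{-1}e^{hu}\,\mathsf n(du)$.

Fix one value of $\beta$. By Proposition \ref{p.key} and Lemma \ref{l.corr}, if $\Delta$ is large, then $\mathsf n((t-\Delta,t])$ is bounded away from $0$ and $\infty$ for large $t$. This gives the bounds for $\#\cP(t,\Delta)$. Summing over consecutive windows gives the bound for $\#\cP(t)$.

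Suppose now that $\mu$ is mixing. The same two statements, together with \eqref{e.box}, show that every limit point of $\mathsf n(t+I)$ lies between $e^{-O(\beta)}(|I|-2\beta)$ and $e^{O(\beta)}(|I|+2\beta)$. Since $\beta$ is arbitrary, $\mathsf n(t+I)\to|I|$ for every bounded interval $I$. Therefore
\[
\#\{\gamma\in\cL_\mu:\ell(\gamma)\le t\}\sim\int_1^t\frac{e^{hu}}u\,du\sim\frac{e^{ht}}{ht}.
\]
Summing over $i$ gives the formula for $\#\cP(t)$, and subtraction gives the one for $\#\cP(t,\Delta)$. Each $\cL_{\mu_i}$ accounts asymptotically for a fraction $1/m$ of the orbits, and the measures of its typical loops are arbitrarily close to $\mu_i$. This proves equidistribution.
\end{proof}

\section{Application: typical vector fields}\label{s.typ}

It remains to show that typically the family of all loops is tame. For analytic flows a very weak bound on margins is enough. As in \cite{AM}, the count is algebraic.

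\begin{lemma}\label{l.an}
Let $X$ be analytic. Suppose that all loops of length at most $T$ have margin at least $e^{-L}$, where $T\le L=L(T)\le e^{o(T)}$. Then the family of all loops is tame.
\end{lemma}

\begin{proof}
Extend $X$ holomorphically to a neighborhood of $M$ in $\mathbb C^n$. Fix an integer $k$. By Gronwall's inequality there are $c,K'$, independent of $k$, such that for $t\le T/k$ the map $f_t$ is holomorphic and uniformly bounded on the complex balls of radius $R=ce^{-K'T/k}$ centered on $M$.

Let $c'$ be small. By Lemma \ref{l.Y}(a), $B_T(x,\vep)$ is covered by $Ce^{\eta T}R^{-3}$ sets $W$ of $d_T$-diameter at most $c'R$. Cut $[T-1,T]$ into $CR^{-1}$ intervals $[\tau,\tau+c'R]$. Since $k$ is arbitrary, it suffices to show that at most $e^{o(T)}$ loops meet a given $W$ and have length in a given interval.

Take $x_0\in W$ and put $x_i=f_{i\tau/k}x_0$. Let $g_0(y,u)=f_u(\exp_{x_0}y)$ near $0\in\RR^4$, and let $g_i=f_{\tau/k}$ near $x_{i-1}$ for $1\le i\le k$. Put $G_i=g_i\circ\dots\circ g_0$. Let $Q_i$ be the corresponding composition of the Taylor polynomials of degree $D$. On balls of radius $R/2$, Cauchy's estimates bound the Taylor errors by $C2^{-D}$ and the Lipschitz constants of the $g_i$ by $C/R$.

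Let $|z|\le R/3$. Suppose that $|G_i(z)-x_i|\le R/3$ for all $i<k$, or that $|Q_i(z)-x_i|\le R/3$ for all $i<k$. For a suitable $D=O_k(L)$, induction on $i\le k$ gives
\[
|G_i(z)-Q_i(z)|\le(C/R)^{i+1}2^{-D}\le\tfrac1{12}\min\{R,e^{-C_0L}\}.
\]
Let $Z$ be the set of $z=(y,u)\in\RR^4$ with
\[
|z|\le R/3,\quad|Q_i(z)-x_i|\le R/3\ \ (i<k),\quad|Q_k(y,u)-Q_0(y,0)|\le\tfrac12e^{-C_0L}.
\]
Each of our loops gives a point of $Z$. On $Z$ we have $d(f_{\tau+u}\exp_{x_0}y,\exp_{x_0}y)\le e^{-C_0L}$. By Lemma \ref{l.isol}, different loops give points in different components of $Z$. The set $Z$ is defined by $k+2$ polynomial inequalities of degree at most $2D^{k+1}$. By Milnor's bound \cite{Mi}, it has at most $C_kD^{4(k+1)}=e^{o(T)}$ components.
\end{proof}

\subsection{Hyperbolicity with probability one}

\begin{proposition}\label{p.KS}
For almost every $\omega$, the singularities of $X_\omega$ are hyperbolic, and for all large $T$ the multipliers of the periodic orbits of period at most $T$ are at distance at least $\exp(-e^{\sqrt T})$ from the unit circle.
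\end{proposition}

The proof adapts to flows the treatment of close returns by Yomdin \cite{Yo1} and by Kaloshin and Hunt \cite{KH}.

Finitely many of the $Y_j$ span all $1$-jets of vector fields at every point. The $1$-jets of non-hyperbolic zeros form a semialgebraic set of codimension $4>\dim M$. So the singularities are almost surely hyperbolic.

The set of such $\omega$ is covered by countably many small product neighborhoods, and we work in one of them. A fixed neighborhood of the singularities then contains no periodic orbit. So there are $\kappa>0$ and finitely many analytic discs $\iota:\{v\in\RR^2:|v|<4\}\to M$ with two properties. The maps $\Phi_\omega(u,v)=f^\omega_u(\iota(v))$, $|u|<3\kappa$, are flow boxes that are analytic uniformly in $\omega$. Every periodic orbit meets $\iota(\{|v|<1\})$ for one of the discs. We fix one disc.

Let $|v|<1$. A time $t>0$ is a \emph{$\varrho$-return} of $v$ if $f^\omega_t\iota(v)=\iota(v')$ with $|v'-v|\le\varrho$. The Poincar\'e map $P$ of a $1$-return $t\le T$ is the second component of $\Phi_\omega^{-1}f_\tau^\omega\iota$, where $\tau\in\kappa\mathbb Z$ and $|\tau-t|\le\kappa$. It is defined on the $e^{-CT}$-neighborhood of $(\omega,v)$ and is injective in $v$. Its partial derivatives in $(\omega,v)$ of order at most three, and the inverse of $DP=D_vP$, are bounded by $e^{CT}$. A matrix $A$ is \emph{$\lambda$-hyperbolic} if $|(A-z)w|\ge\lambda|w|$ for all $w\in\mathbb C^2$ and $|z|=1$.

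\begin{lemma}\label{l.simple}
There is $C_2\ge1$ such that, with $\lambda(T,L)=\exp(-C_2(TL)^{1.1})$, the following holds almost surely for all large integers $T$ and all integers $L\ge T$. If the first $e^{-L}$-return of $v$ is at most $T$ and is a $\lambda(T,L)$-return, then $DP(v)$ is $\lambda(T,L)$-hyperbolic.
\end{lemma}

\begin{proof}
Put $F(\omega,v)=(P(v)-v,DP(v))\in\RR^6$. We first show that at such a return, $F$ is a quantitative submersion in $\omega$.

Let $v_1,\dots,v_q$, with $q\le CT$, be the intermediate crossings of the disc. They satisfy $|v_i-v|>e^{-L}$. For an affine map $a:\RR^2\to\RR^2$ put
\[
Q(w)=a(w)\prod_{i=1}^q\frac{|w-v_i|^2}{|v-v_i|^2}.
\]
In the flow box let $Y=\varphi_1(u)\varphi_2(w)\,(0,Q(w))$. Here $\varphi_1,\varphi_2$ are fixed cutoffs of Gevrey class $1.1$. The first is supported in $(\kappa,2\kappa)$ and has integral $1$. The second equals $1$ for $|w|\le2$ and vanishes for $|w|\ge3$.

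Adding $sY$ to $X_\omega$ inserts the time-$s$ map of $\varphi_2Q$ after each crossing. Since $Q$ and $DQ$ vanish at the $v_i$, the derivative of $F$ at $s=0$ is
\[
\big(DP(v)Q(v),\ D^2P(v)[Q(v),\cdot\,]+DP(v)DQ(v)\big).
\]
We can choose $a$ so that this is any given unit vector of $\RR^6$, with $|Q|\le e^{CTL}$ on the complex ball of radius $5$.

Extend $Y$ to the torus $\RR^n/2\pi\mathbb Z^n$, using the analytic retraction onto $M$ and another Gevrey cutoff. Its Fourier coefficients are at most $\exp(CTL-c|k|^{1/1.1})$. The derivative of $F$ in the direction of a vector field is at most $e^{CT}$ times the $C^2$ norm of that field. So truncating the series at $|k|\le D=C(TL)^{1.1}$ changes this derivative by at most $1/2$. The truncated field, projected to $TM$, corresponds to a variation of $(\omega_j)_{|j|\le D}$ of norm at most $e^{CD}$. Hence all six singular values of the derivative of $F$ in these variables are at least $e^{-CD}$. By the Cauchy--Binet formula, there is a set $J$ of six indices with $|j|\le D$ such that
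\[
|\det\partial_{\omega_J}F|\ge\varsigma:=e^{-CD}.
\]

Now let $\lambda=\lambda(T,L)$. Let $\Omega_\lambda\subset\RR^6$ be the set of pairs $(w,A)$ such that $|w|\le\lambda$, $\|A\|\le e^{CT}$ and $A$ is not $\lambda$-hyperbolic. Such a matrix has an eigenvalue within $e^{CT}\lambda^{1/2}$ of the unit circle. Integrating along rays in the space of matrices gives $\operatorname{Leb}(\Omega_\lambda)\le e^{CT}\lambda^{5/2}$.

Fix $\tau$, $J$ and the coordinates of $\omega$ outside $J$. Cut the range of $\omega_J$ into $C\varsigma^{-12}$ cubes of side $\varsigma^2$, and the range of $v$ into $C\lambda^{-2}$ squares of side $\lambda$. Suppose that the product of a cube and a square contains a counterexample $(\omega^0,v^0)$ to the lemma with these $\tau$ and $J$. If the constant in $\varsigma$ is large, then $F(\cdot,v^0)$ is injective on the cube, with Jacobian at least $\varsigma/2$. Every such counterexample $(\omega,v)$ in the product has $F(\omega,v^0)\in\Omega_{e^{CT}\lambda}$. So the corresponding $\omega_J$ have measure at most $\varsigma^{-1}e^{CT}\lambda^{5/2}$.

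Summing over cubes, squares, $\tau$ and $J$, the probability of a counterexample for given $(T,L)$ is at most $e^{CD}\lambda^{1/2}$. This is less than $e^{-L}$ if $C_2$ is large. The Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.KS}]
Let $\gamma$ be a periodic orbit through $\iota(v)$, $|v|<1$, with prime period $\ell\le T$, where $T$ is large. Put $L_0=T^3$ and $L_{i+1}=\lceil-3\log\lambda(T,L_i)\rceil$. Let $t_i$ be the first $e^{-L_i}$-return of $v$. Then $\kappa\le t_0\le t_1\le\dots\le\ell$.

Suppose $t_{i+1}>t_i$, with $i\ge1$. The flow for time $t_{i+1}-t_i\ge\kappa$ brings $\iota(v)$ within $e^{CT-L_i}$ of itself. So an $e^{-L_{i-1}}$-return occurs very near that time, and $t_{i+1}\ge t_i+0.9\,t_{i-1}\ge1.9\,t_{i-1}$. Hence $t_{i+1}=t_i$ for some $i\le C+2\log T/\log1.9$. For this $i$ put $\lambda=\lambda(T,L_i)$. Then
\[
\log\log\lambda^{-1}\le C(1.1)^i\log T\le CT^{0.3}\log T .
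\]
The Poincar\'e map $P$ of the return $t_i$ satisfies $|P(v)-v|\le\lambda^3$. By Lemma \ref{l.simple}, $A=DP(v)$ is $\lambda$-hyperbolic. It remains to show that $P(v)=v$, for then $t_i=\ell$ and $A=A_\gamma$.

Since $\lambda\le e^{-T^3}$, the points $v_j=P^j(v)$, $0\le j\le CT$, are defined and lie within $\lambda^2$ of $v$. They belong to $\gamma$, which meets the disc $O(T)$ times. As $P$ is injective, the sequence $(v_j)$ is periodic. The differences $w_j=v_{j+1}-v_j$ satisfy
\[
|w_{j+1}-Aw_j|\le e^{CT}\lambda^2|w_j|\le\tfrac12\lambda|w_j| .
\]
On the other hand, $\lambda$-hyperbolicity and Parseval's identity give $\sum|w_{j+1}-Aw_j|^2\ge\lambda^2\sum|w_j|^2$, with sums over one period. So all the $w_j$ vanish.
\end{proof}

\subsection{Proof of Theorems \ref{m.dense} and \ref{m.ae}}

\begin{proof}[Proof of Theorem \ref{m.ae}]
Let $\omega$ be as in Proposition \ref{p.KS}. Since the singularities are hyperbolic, $\max_\gamma|X_\omega|$ is bounded below. Powers of a multiplier are at least as far from the unit circle as the multiplier itself. So Lemma \ref{l.an} applies, and the family of all loops is tame.

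The ratio of the periods of two distinct hyperbolic periodic orbits is a differentiable function of the vector field. Its derivative is nonzero, as a time change near one of the orbits shows. The span of the $Y_j$ is $C^1$ dense, so at every $\omega$ some partial derivative of the ratio is nonzero. By Fubini's theorem its level sets have measure zero. Countably many local continuations account for all hyperbolic periodic orbits of all $X_\omega$. Hence, almost surely, no two periods are commensurable. Theorems \ref{t.mme}(3) and \ref{t.main} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{m.dense}]
Analytic fields are $C^\infty$ dense, and $\vep_0$ is arbitrary. So it suffices to approximate an analytic field $X$ that satisfies the conclusion of Proposition \ref{p.KS}. If $h=0$, then $X$ itself will do, by Lemma \ref{l.an} and \eqref{e.upper}.

Suppose $h>0$. Consider the separable Banach space of real Fourier series $g$ on $\RR^n/2\pi\mathbb Z^n$ with norm $\sum|\hat g(k)|e^{|k|}$, and let $\|g-1\|<1/2$. The analytic field $X/g$ has the same periodic orbits and multipliers as $X$, and its periods are $\ell(\gamma)\mu_\gamma(g)$. So Lemma \ref{l.an} still applies. Its periods are pairwise incommensurable for $g$ outside countably many closed hyperplanes.

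The invariant probability measures of $X/g$ are $g\nu/\nu(g)$, with $\nu$ invariant for $X$. Their entropies are $h_\nu(X)/\nu(g)$, by \cite{To}. Thus the topological entropy
\[
H(g)=\max_\nu\frac{h_\nu(X)}{\nu(g)}
\]
is a positive, continuous and convex function of $g$. By Mazur's theorem, it is G\^ateaux differentiable on a residual set. At a point $g$ of that set, every maximizing $\nu$ satisfies $DH(g)u=-H(g)\nu(u)/\nu(g)$ for all $u$. This determines $\nu$, so $X/g$ has a unique MME.

Choose such a $g$ close to $1$ and outside the hyperplanes. Theorems \ref{t.mme}(3) and \ref{t.main} apply to $X/g$, with $m=1$.
\end{proof}

\end{document}
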